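\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{prob}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}

\title[Rational points on curves of small rank]{A nearly linear bound for rational points on curves of small rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count rational points on curves of genus $g$ and Mordell--Weil rank $r\le g-3$. We prove a Clifford inequality for the slopes of differentials along the skeleton of a $p$-adic curve. From it we deduce that such a curve over $\Q$ has at most $(24r+66)(g-1)$ rational points, which extends Stoll's rank-favorable estimate from hyperelliptic curves to all curves. We then show that over a number field of degree $d$ the number of points is $O_d(g\log^*(r+2))$, where $\log^*$ is the iterated logarithm. This improves the quadratic bound of Katz, Rabinoff, and Zureick-Brown. For $r\le g-3$, it gives the linear bound asked for by Stoll up to the factor $\log^*(r+2)$.
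\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper concerns the growth, with the genus, of the number of rational points on a curve of small Mordell--Weil rank. We draw on the Chabauty--Coleman method at primes of bad reduction \cite{stoll}, \cite{krzb}, and note a resemblance to the study of pencils through harmonic morphisms of metric graphs \cite{chan}. All curves are smooth, projective, and geometrically connected.

Coleman's bound \cite{coleman} for a curve of genus $g$ and rank $r<g$ depends on a prime of good reduction. Stoll removed this dependence by fixing a small prime and integrating on $p$-adic annuli as well as on disks. The principal results of that method are as follows.

\begin{theorem}[\cite{stoll}, \cite{krzb}]\label{t:known}
Let $X/\Q$ be a curve of genus $g$ whose Jacobian has Mordell--Weil rank $r\le g-3$.
\begin{enumerate}
\item If $X$ is hyperelliptic, then $\#X(\Q)\le 8rg+33(g-1)+1$.
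\item In general, $\#X(\Q)\le 84g^2-98g+28$.
\end{enumerate}
\end{theorem}

Kantor \cite{kantor} extended the first bound to curves $y^m=f(x)$, with constants depending on $m$ and a stronger hypothesis on the rank. Height methods give bounds in every rank \cite{dgh}, and these were recently made explicit by Yu, Yuan, and Zhou \cite{yyz}, but with a leading factor of order $g^8$.

The second bound in Theorem \ref{t:known} does not improve when $r$ is small, and both bounds are quadratic when $r$ is proportional to $g$. The two parts of the next problem were raised in \cite{kantor} and, without restriction on $r$, at the end of \cite[\S2]{stoll}. See also \cite[\S1]{problems}.

\begin{prob}\label{p:main}
Consider all curves of genus $g$ and rank $r\le g-3$ over number fields of degree $d$.
\begin{enumerate}
\item Is the number of rational points $O_d((r+1)g)$?
\item Is it $O_d(g+r)$, that is, $O_d(g)$?
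\end{enumerate}
\end{prob}

We answer (1) affirmatively. We prove (2) up to an iterated logarithm, which we have not been able to remove. There are three main results. The first is local, and its terms are explained in Section 2.

\begin{theorem}\label{t:slopesintro}
Let $X$ be a curve of genus $g$ with a rational point over a $p$-adic field, and let $V\subseteq H^0(X,\Omega^1)$ have codimension at most $r$, where $r\le g-3$. After a finite unramified extension, $V$ has a three-dimensional subspace whose nonzero elements have all their slopes in $[-(2r+5),2r+5]$ along every chain of the minimal regular model.
\end{theorem}

\begin{theorem}\label{t:bilinearintro}
A curve $X/\Q$ of genus $g$ and Mordell--Weil rank $r\le g-3$ satisfies
\[ \#X(\Q)\le (24r+66)(g-1). \]
\end{theorem}

This is smaller than $84g^2-98g+28$ for every admissible pair $(g,r)$. For $x\ge1$, let $\log^*x$ be the number of times $\log_2$ must be applied to $x$ to reach a number at most $1$. For example, $\log^*x\le5$ for $x\le 2^{65536}$.

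\begin{theorem}\label{t:mainintro}
Let $X$ be a curve of genus $g$ over a number field $F$ of degree $d$, with Jacobian $J$, and let $p$ be the least prime greater than $d+1$. If $P_0\in X(F)$ and $\Gamma\subseteq J(F)$ is a subgroup of rank $r\le g-3$, then
\[ \#\{P\in X(F): [P-P_0]\in\Gamma\}\le 2000\,(p^d+1)(g-1)\log^*(r+2). \]
In particular, $\#X(\Q)\le 8000\,(g-1)\log^*(r+2)$ when $F=\Q$ and $J(\Q)$ has rank $r\le g-3$.
\end{theorem}

Theorem \ref{t:mainintro} improves the order of growth in Theorem \ref{t:known} even for hyperelliptic curves. The factor $g$ cannot be reduced, since a hyperelliptic curve may have $2g+2$ rational Weierstrass points, and their differences are torsion.

Our slope bound has a parallel in Chan \cite{chan}. There a pencil of degree two on a metric graph is realized as a harmonic morphism to a tree, stretching edges by integer factors, and the proof rests on a bound for the slopes of the functions in the pencil \cite[Lemma 3.1]{chan}. Slopes are bounded here too, with ratios of Chabauty differentials in place of the hyperelliptic map. These ratios may have degree $2g-2$, but Theorem \ref{t:slopesintro} lets us choose them with stretching factors $O(r)$. Their ramification has total size $O(g)$ and is shared among all the annuli, so an average annulus carries very few points.

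Some ideas should be credited. Clifford's theorem was brought into Chabauty's method, on disks, in \cite{stoll06} and \cite{kzb}. Counting zeros by Wronskians and repeated use of Rolle's theorem is classical over the reals; see \cite{vvdp}. Counting the valuations of $p$-adic zeros first, and then the zeros of each valuation, follows Lenstra \cite{lenstra}.

Section 2 fixes notation and recalls what we need from \cite{stoll}. Theorems \ref{t:slopesintro}, \ref{t:bilinearintro}, and \ref{t:mainintro} occupy Sections 3, 4, and 5.

\section{Definitions and notation}

Let $k$ be a finite extension of $\Q_p$ with ramification index $e$, residue field $\F_q$, and uniformizer $\pi$. We normalize the valuation by $v(\pi)=1$. Let $X/k$ be a curve of genus $g\ge3$ with a point $P_0\in X(k)$, and let $J$ be its Jacobian. We work over a finite unramified extension $K/k$ with ring of integers $R$. We take $K$ so large that the components of the special fiber of the minimal regular model, and their intersection points, are defined over its residue field.

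Except in Section 3, where it is not needed, we assume $e<p-1$, and we put $\mu=(p-1)/(p-1-e)$. Since $p^j-1\ge j(p-1)$, every nonzero integer $n$ satisfies $v(n)\le e(|n|-1)/(p-1)$. Hence
\begin{equation}\label{e:vn}
v(n)\le |n|-1\qquad\text{and}\qquad |n|-1\le\mu\,\bigl(|n|-1-v(n)\bigr).
\end{equation}

\subsection{Laurent series and their slopes}
For an open interval $I$, let $A_I$ be the annulus $\{v(t)\in I\}$ over $K$. Let $I_\rho$ be the set of points of $I$ at distance greater than $\rho$ from both ends. If $\varphi=\sum a_nt^n$ is a nonzero analytic function on $A_I$, then
\[ N_\varphi(x)=\min_n\,\bigl(v(a_n)+nx\bigr) \]
is concave and piecewise linear on $I$, and $N_{\varphi\psi}=N_\varphi+N_\psi$. An exponent attaining the minimum is {\bf dominant} at $x$. If there is more than one, then $x$ is a {\bf break}. The {\bf slopes} of $\varphi$ are the slopes of $N_\varphi$. We say that $\varphi$ has {\bf steepness} at most $H$ if its slopes, or equivalently its dominant exponents, lie in $[-H,H]$.

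By the theory of Newton polygons, the number of zeros of $\varphi$ of valuation $x$ is the difference between the largest and smallest dominant exponents at $x$. The function $\varphi$ is a unit on $A_I$ precisely when it has no breaks, and we then say that it is a {\bf unit on $I$}.

Suppose that $m$ is dominant at $x-\rho$ and $n>m$, or that $m$ is dominant at $x+\rho$ and $n<m$. Then
\begin{equation}\label{e:gap}
v(a_n)+nx\ \ge\ v(a_m)+mx+\rho\,|n-m|.
\end{equation}
If $\varphi$ is a unit on $I$ of slope $m$, then \eqref{e:gap} holds strictly for all $x\in I_\rho$ and all $n\ne m$. We write $\theta=t\,d/dt$.

\subsection{Chains and annuli}
Let $\cX$ be the minimal regular model of $X$, base changed to $R$. Consider the $(-2)$-curves of multiplicity one that meet the rest of the special fiber in two distinct points. As explained in \cite[\S4]{stoll}, they form maximal {\bf chains} $E_1,\dots,E_{L-1}$. Each chain joins two components $E_0$ and $E_L$ of multiplicity one, which may coincide.

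Contracting a chain gives an ordinary double point with completed local ring $R[[t,t']]/(tt'-\pi^L)$. The points reducing to the chain thus form an annulus $A_{(0,L)}$, and its $K$-points with $v(t)=j$ reduce to $E_j$. The interval $(0,L)$ is the corresponding edge of the skeleton. At the node where the chain leaves $E_0$, the completed local ring of $\cX$ is $R[[t,w]]/(tw-\pi)$, and the same holds at the other end with $t'$ in place of $t$. On this annulus we write a differential as
\[ \omega=\varphi_\omega\,\frac{dt}{t},\qquad \varphi_\omega=\sum_n a_n(\omega)\,t^n. \]
The slopes of $\omega$ along the chain are by definition those of $\varphi_\omega$.

\begin{proposition}[Stoll]\label{p:chains}
There is an integer $0\le\beta\le g$ such that there are at most $2g-3+\beta$ chains, and at most $(2g-2)(q+1)+3q(g-\beta)$ smooth $\F_q$-points of the special fiber lie on no chain.
\end{proposition}

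\begin{proof}
Let $a$ be the sum of the geometric genera of the components. By \cite[Theorem 4.1]{stoll}, there are $\beta,u\ge0$ with $\beta+u+a\le g$ and the following properties. There are at most $2g-3+\beta$ chains. The remaining components of multiplicity one consist of at most $3u$ curves meeting the smooth locus in an affine line, and at most $2g-2$ others. By the Weil bound they carry at most $3qu+(2g-2)(q+1)+2a\sqrt q$ smooth $\F_q$-points.
\end{proof}

\subsection{Abelian integrals}
For $\omega\in H^0(X_K,\Omega^1)$ and $P\in X(K)$, let $\lambda_\omega(P)$ be the pairing of $\omega$ with $\log_J[P-P_0]$. On the residue disk of a smooth point of the special fiber, $\lambda_\omega$ is given by a power series with differential $\omega$. Let $\Log$ be the branch of the logarithm with $\Log\pi=0$. Since $e<p-1$, it maps $K^\times$ into $\pi R$.

\begin{proposition}[{Stoll \cite[\S7]{stoll}; see also \cite[\S3]{krzb}}]\label{p:integral}
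For each chain there is a linear form $b$ on $H^0(X_K,\Omega^1)$ such that, on the $K$-points of the associated annulus,
\[ \lambda_\omega=\sum_{n\ne0}\frac{a_n(\omega)}{n}\,t^n+a_0(\omega)\Log t+b(\omega)\,v(t)+c(\omega) \]
for some constant $c(\omega)\in K$.
\end{proposition}

Fix a subgroup $\Gamma\subseteq J(k)$ of rank $r\le g-3$, and put
\[ Z=\{P\in X(k):[P-P_0]\in\Gamma\},\qquad B=2r+5. \]
In Sections 4 and 5, $V\subseteq H^0(X_K,\Omega^1)$ is the annihilator of $\log_J\Gamma$. It has codimension at most $r$, and $\lambda_\omega$ vanishes on $Z$ for every $\omega\in V$.

\section{How steep must a differential be?}

This section proves Theorem \ref{t:slopesintro}. Let $\Lambda=H^0(\cX,\omega_{\cX/R})$, a lattice in $H^0(X_K,\Omega^1)$. The main step is an analogue, at a node, of the fact that the $(s+1)$st Weierstrass gap is at most $2s+1$. As in the classical case, the reason is that the nongaps form a semigroup.

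Fix a chain. The dualizing sheaf is generated by $dt/t$ at its first node. So for $\omega\in\Lambda$ all the $a_n(\omega)$ lie in $R$, and $a_n(\omega)\in\pi^{|n|}R$ when $n<0$.

\begin{lemma}\label{l:clifford}
Let $\Lambda'\ne0$ be a direct summand of $\Lambda$ of corank $s$. Let $\delta$ be the minimum of $v(a_n(\omega))$ over $\omega\in\Lambda'$ and $n\in\Z$, and let $m$ be the least $n$ for which it is attained. Then $m\le 2s+1$.
\end{lemma}

\begin{proof}
Put $R'=R/\pi^{\delta+1}$ and $Y=\cX\otimes_RR'$. Let $z$ be the first node of the chain, and let $\widehat\cO=R'[[t,w]]/(tw-\pi)$ be the completed local ring of $Y$ at $z$. As $tw$ is nilpotent, the punctured spectrum of $\widehat\cO$ is the spectrum of $R'((t))\times R'((w))$. The local cohomology sequence at $z$ therefore reads
\begin{equation}\label{e:local}
H^0(Y\setminus z,\cO_Y)\longrightarrow\frac{R'((t))\times R'((w))}{\widehat\cO}\longrightarrow H^1(Y,\cO_Y).
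\end{equation}
Since $\cX$ is regular and has a section, it is cohomologically flat, so $H^1(\cX,\cO_\cX)$ is free \cite[\S9.1]{liu}. Duality \cite[\S6.4]{liu} then identifies $H^1(Y,\cO_Y)=H^1(\cX,\cO_\cX)\otimes R'$ with $\Hom_R(\Lambda,R')$. Up to sign, the class of $(\varphi,0)$ is the form $\omega\mapsto\res_{t=0}(\varphi\omega)$. (For large $N$, the pair $(t^{-i},0)$ is the reduction of the polar part $t^{N-i}/(t^N-w^N)$. So this formula follows from the description of Serre duality by residues on the generic fiber.)

Call $\varphi\in R'((t))$ {\bf null} if $\res(\varphi\omega)=0$ in $R'$ for every $\omega\in\Lambda$. Let $S$ be the set of $i\ge1$ such that some null series, reduced modulo $\pi$, has a pole of order exactly $i$.

\begin{claim}\label{c:semigroup}
The set $S$ is closed under addition.
\end{claim}

\begin{proof}[Proof of Claim \ref{c:semigroup}]
By \eqref{e:local}, $\varphi$ is null if and only if there are $h\in H^0(Y\setminus z,\cO_Y)$ and $y\in\widehat\cO$ with $h=(\varphi,0)+y$. Let $h'=(\varphi',0)+y'$ be a second such function, and write $y_t,y'_t$ for the images of $y,y'$ in $R'((t))$. Then
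\[ hh'=(\varphi\varphi'+\varphi y'_t+\varphi'y_t,\ 0)+yy', \]
so $\varphi\varphi'+\varphi y'_t+\varphi'y_t$ is null. Modulo $\pi$, the series $y_t$ and $y_t'$ have no pole. Hence positive pole orders add.
\end{proof}

Now suppose $m\ge2s+2$. Some $\omega\in\Lambda'$ has expansion
\[ \pi^\delta(\epsilon t^m+\text{higher terms})\,dt/t \]
over $R'$, with $\epsilon$ a unit. If $\varphi$ has a pole of order exactly $m$ modulo $\pi$, then $\res(\varphi\omega)$ is $\pi^\delta$ times a unit, which is nonzero in $R'$. Thus $m\notin S$.

Let $\eta_1,\dots,\eta_s$ span a complement of $\Lambda'$ in $\Lambda$. The kernel of
\[ Rt^{-1}\oplus\dots\oplus Rt^{-(m-1)}\longrightarrow R^s,\qquad \varphi\longmapsto\bigl(\res(\varphi\eta_i)\bigr)_i, \]
is a direct summand of rank at least $m-1-s$. Its elements are null, because $a_1,\dots,a_{m-1}$ vanish on $\Lambda'$ modulo $\pi^{\delta+1}$. Their reductions modulo $\pi$ form a space of dimension at least $m-1-s$, so they have at least that many distinct pole orders. As $m-1-s>(m-1)/2$, the set $S$ contains both $i$ and $m-i$ for some $i$. Claim \ref{c:semigroup} gives $m\in S$, a contradiction.
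\end{proof}

\begin{corollary}\label{c:clifford}
Let $\Lambda'$ be as above and let $x\in(0,L)$. If the pair $(\omega,n)\in\Lambda'\times\Z$ minimizes $v(a_n(\omega))+nx$, then $|n|\le2s+1$.
\end{corollary}

\begin{proof}
If $n>m$, then $v(a_n(\omega))+nx>\delta+mx$, and the right side is the value of another pair. So $n\le m\le2s+1$. The same argument with $t'=\pi^L/t$ gives $-n\le2s+1$.
\end{proof}

We can now choose one space of differentials that works along all chains at once.

\begin{theorem}\label{t:slopes}
Let $V\subseteq H^0(X_K,\Omega^1)$ have codimension at most $r$, where $r\le g-3$. If the residue field of $K$ is large enough in terms of $g$, then there is a three-dimensional subspace $U\subseteq V$ whose nonzero elements have steepness at most $B=2r+5$ along every chain.
\end{theorem}

\begin{proof}
Let $\Lambda_1=V\cap\Lambda$. Fix a chain and an irrational $x\in(0,L)$. For $i=1,2,3$ in turn, choose $(\eta_i,m_i)\in\Lambda_i\times\Z$ minimizing $v(a_{m_i}(\eta_i))+m_ix$, and put $\Lambda_{i+1}=\Lambda_i\cap\ker a_{m_i}$. Then $\Lambda_i=R\eta_i\oplus\Lambda_{i+1}$, and the $m_i$ are distinct. For $i\le3$, the module $\Lambda_i$ is a nonzero direct summand of $\Lambda$ of corank at most $r+2$. So $|m_i|\le B$ by Corollary \ref{c:clifford}.

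The module $\Lambda_4$ depends only on the chain and on $(m_1,m_2,m_3)$. Thus at most $(3g-3)(2B+1)^3$ such modules occur as the chain and $x$ vary. Each is a direct summand of $\Lambda_1$ of corank three. Since the residue field is large, they have a common complement modulo $\pi$, and it lifts to a common complement $M\subseteq\Lambda_1$. Let $U=M\otimes K$.

For a given chain and $x$, the module $M$ has a basis $\eta_i'=\eta_i+\xi_i$ with $\xi_i\in\Lambda_4$. We have $\eta_i'\in\Lambda_i$ and $a_{m_i}(\eta_i')=a_{m_i}(\eta_i)$, so $\eta_i'$ has slope $m_i$ at $x$. For a nonzero multiple of $\eta_i'$, the value of $N$ at $x$ lies in $\Z+m_ix$, and these three sets are disjoint. Therefore every nonzero element of $U$ has slope $m_1$, $m_2$, or $m_3$ at $x$. Irrational points are dense, so the theorem follows.
\end{proof}

This proves Theorem \ref{t:slopesintro}. From now on we assume that $K$ is large enough, and we fix such a subspace $U$ of the annihilator $V$ of $\log_J\Gamma$.

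\section{A rank-favorable bound for all curves}

Here we combine Theorem \ref{t:slopes} with a Newton polygon count on each disk and each annulus. The first lemma is standard, and we include its short proof.

\begin{lemma}\label{l:disks}
At most $N+\mu(2g-2)$ points of $Z$ reduce to a given set of $N$ smooth $\F_q$-points of the special fiber.
\end{lemma}

\begin{proof}
Fix $0\ne\omega\in V$. On one of the residue disks $\{v(t)>0\}$, write $\omega=\sum_{n\ge1}a_nt^n\,dt/t$. If $\omega$ has $m-1$ zeros on the disk, then $v(a_n)\ge v(a_m)$ for all $n$. So a positive exponent $n$ that is dominant for $\lambda_\omega=c+\sum a_nt^n/n$ at $x=1$ satisfies $n-v(n)\le m$. By \eqref{e:vn} we get $n\le1+\mu(m-1)$, and this bounds the number of zeros of $\lambda_\omega$ with $v(t)\ge1$. Now sum over the disks, using that $\omega$ has $2g-2$ zeros.
\end{proof}

\begin{lemma}\label{l:annuli}
At most $2+\mu(4r+8)$ points of $Z$ reduce to any one chain.
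\end{lemma}

\begin{proof}
Choose $0\ne\omega\in U$ with $a_0(\omega)=b(\omega)=0$. By Proposition \ref{p:integral}, the points in question are zeros of $f=c+\sum_{n\ne0}a_nt^n/n$ with $1\le v(t)\le L-1$. Let $m$ be the slope of $\omega$ just to the right of $0$. Then $0<|m|\le B$, and $v(a_n)\ge v(a_m)$ for all $n$. As in Lemma \ref{l:disks}, every exponent dominant for $f$ at $x=1$ is at most $1+\mu(B-1)$. By symmetry, every exponent dominant at $x=L-1$ is at least $-1-\mu(B-1)$. So there are at most $2+2\mu(B-1)$ zeros in this range.
\end{proof}

Adding these estimates by means of Proposition \ref{p:chains}, we obtain the following.

\begin{theorem}\label{t:bilinear}
For some $0\le\beta\le g$,
\[ \#Z\le(2g-2)(q+1+\mu)+3q(g-\beta)+(2g-3+\beta)\bigl(2+\mu(4r+8)\bigr). \]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:bilinearintro}]
We may assume that there is a point $P_0\in X(\Q)$. Take $k=\Q_3$ and $\Gamma=J(\Q)$, so that $q=3$ and $\mu=2$. The bound in Theorem \ref{t:bilinear} is largest for $\beta=g$, where it equals $12(g-1)+(3g-3)(8r+18)=(24r+66)(g-1)$.
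\end{proof}

\begin{remark}\label{r:fields}
For a number field of degree $d$, take $k$ to be its completion at a place over the least prime $p>d+1$. Then $e<p-1$, $q\le p^d$, and $\mu<p$. So Theorem \ref{t:bilinear} settles Problem \ref{p:main}(1) for every $d$.
\end{remark}

\section{Wronskians and occupied components}

The zeros counted in Lemma \ref{l:annuli} need not be defined over $k$. To do better, we count the components on which the points of $Z$ lie. Call an integer $j\in(0,L)$, and the component $E_j$, {\bf occupied} if some point of $Z$ reduces to $E_j$. We will cut the chains into $O(g)$ intervals and show that each has $O(\log^*(r+2))$ occupied points.

\subsection{Two lemmas}
The first lemma is a form of Rolle's theorem, valid away from the ends of an interval.

\begin{lemma}\label{l:rolle}
Let $\psi$ be a nonconstant analytic function on $A_I$.
\begin{enumerate}
\item If $\psi-c$ has steepness at most $H$ for every $c\in K$, then $\theta\psi$ has steepness at most $2H$ on $I_1$.
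\item If $\theta\psi$ is a unit on $I$ of steepness at most $\rho$, then $\psi$ has at most one break in $I_\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\psi=\sum c_nt^n$. For (1), let $x\in I_1$, and let $m$ be dominant for $\psi-c_0$ at $x-1$. Then $0<|m|\le H$. If $n>2H$, then $n-m>H>v(m)$, so \eqref{e:gap} gives $v(nc_n)+nx>v(mc_m)+mx$. Thus $n$ is not dominant for $\theta\psi$ at $x$. The case $n<-2H$ is symmetric.

For (2), let $m$ be the slope of $\theta\psi$, so that $1\le|m|\le\rho$. Let $n\ne0,m$. By \eqref{e:vn},
\[ v(n)\le\rho+|n-m|-1\le\rho\,|n-m|. \]
The strict form of \eqref{e:gap} for $\theta\psi$ now gives $v(c_n)+nx>v(c_m)+mx$ on $I_\rho$. So $N_\psi$ is the minimum of $v(c_0)$ and $v(c_m)+mx$ there.
\end{proof}

The second lemma is the source of the iterated logarithm. Since $p^2\ge8(p-2)\ge8e$, we have
\begin{equation}\label{e:pj}
p^j\ge 2e\cdot2^j\ge4ej\qquad\text{for all integers }j\ge2.
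\end{equation}

\begin{lemma}\label{l:tower}
Let $y_0<y_1<\dots<y_s$ be integers, with $s\ge1$, and let $\xi\in K$. Suppose that $2v(y_i-\xi)\ge y_i-y_0$ for $1\le i\le s$. Then
\[ s\le2+\log^*\left\lceil\frac{y_s-y_0}{2e}\right\rceil. \]
\end{lemma}

\begin{proof}
We may assume $s\ge3$. Put $u_i=\lceil(y_i-y_0)/(2e)\rceil$. For $1\le i<s$ we have $2v(y_{i+1}-y_i)\ge y_i-y_0$, so $p^{u_i}$ divides $y_{i+1}-y_i$. In particular $y_3-y_0>2p$, whence $u_3\ge2$. For $3\le i<s$, it follows from \eqref{e:pj} that $u_{i+1}\ge p^{u_i}/(2e)\ge2^{u_i}$. Therefore $\log^*u_s\ge s-2$.
\end{proof}

\subsection{Plain intervals}
For each chain, choose a nonzero $\eta\in U$ with $a_0(\eta)=b(\eta)=0$. Then choose a basis $\omega_1,\omega_2,\omega_3$ of $U$ such that none of these finitely many differentials lies in the span of $\omega_1$ and $\omega_2$. Along a chain, write $\varphi_i=\varphi_{\omega_i}$, and for $j=1,2,3$ let
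\[ W_j=\det\bigl(\theta^{\,l-1}\varphi_i\bigr)_{1\le i,l\le j}. \]
These are the local expressions of global Wronskians, which are sections of the first, third, and sixth powers of $\Omega^1$. The Wronskians are nonzero, as the characteristic is zero, so together they have $20(g-1)$ zeros on $X$.

From each interval $(0,L)$, delete the breaks of $W_1W_2W_3$. We call the remaining open intervals {\bf plain}. The annuli are disjoint and there are at most $3g-3$ of them, so there are at most $23(g-1)$ plain intervals in all. Put
\[ \ell=2+\log^*(225B). \]

\begin{proposition}\label{p:plain}
A plain interval $I$ has at most $12\ell+14$ occupied points.
\end{proposition}

\begin{proof}
There are at most four integers in $I\setminus I_2$. So we may assume that $I_2$ is nonempty, and we must show that it has at most $12\ell+10$ occupied points. The functions $\varphi_1$ and
\[ \chi=\theta(\varphi_2/\varphi_1)=W_2/W_1^2 \]
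are units on $I$. If $\omega\in U$ is not a multiple of $\omega_1$, then $\varphi_\omega/\varphi_1-c$ has steepness at most $2B$ for every $c\in K$, by Theorem \ref{t:slopes}. Lemma \ref{l:rolle}(1) then shows that
\begin{equation}\label{e:4B}
\theta(\varphi_\omega/\varphi_1)\text{ has steepness at most }4B\text{ on }I_1.
\end{equation}
In particular this holds for $\chi$. We first locate the occupied points roughly.

\begin{claim}\label{c:windows}
The occupied points of $I$ lie in at most nine disjoint intervals, each of length at most $225B$.
\end{claim}

\begin{proof}[Proof of Claim \ref{c:windows}]
Let $\eta$ be the differential chosen for this chain, and let $\gamma\ne0$ be its coefficient on $\omega_3$. By Proposition \ref{p:integral}, $\lambda_\eta$ is given by an analytic function $\psi_0$. Every occupied point is a break of $\psi_0$. Put $\psi_1=\varphi_\eta/\varphi_1$ and $\psi_2=(\theta\psi_1)/\chi$. Then
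\[ \theta\psi_0=\varphi_1\psi_1,\qquad\theta\psi_1=\chi\psi_2,\qquad\theta\psi_2=\gamma\,W_1W_3/W_2^2. \]
For $c\in K$, the function $\psi_2-c=\theta\bigl((\varphi_\eta-c\varphi_2)/\varphi_1\bigr)/\chi$ has steepness at most $8B$ on $I_1$, by \eqref{e:4B}. So $\theta\psi_2$ has steepness at most $\rho=16B$ on $I_2$, by Lemma \ref{l:rolle}(1). The same bound holds for $\theta\psi_1$ and for $\theta\psi_0=\varphi_\eta$.

We apply Lemma \ref{l:rolle}(2) three times. Since $\theta\psi_2$ is a unit on $I_2$, the function $\psi_2$ is a unit on at most two open intervals, which omit length at most $2\rho$ from $I_2$. On each of them $\theta\psi_1$ is a unit. So $\psi_1$ is a unit on at most four open intervals, which omit a further length of at most $4\rho$. Likewise $\psi_0$ is a unit on at most eight open intervals, which omit a further length of at most $8\rho$. The complement of these in $I$ has at most nine components, and total length at most $4+14\rho\le225B$.
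\end{proof}

To count within these nine intervals, we use a different integral.

\begin{claim}\label{c:form}
There are a differential $\omega\in U$, a coordinate $\tau$ on $A_{I_1}$ with $v(\tau)=v(t)$, and constants $a,b,c\in K$ such that
\[ \lambda_\omega=f(\tau)+a\Log\tau+b\,v(\tau)+c,\qquad f=\sum_{n\ne0}\frac{c_n}{n^\kappa}\,\tau^n, \]
on the $K$-points of $A_{I_1}$. Here $\kappa\in\{1,2\}$, the series $\sum_{n\neq0} c_n\tau^n$ is a unit on $I_1$ whose slope $m$ satisfies $|m|\le4B$, and $v(a)>N_f(x)$ for all $x\in I_1$.
\end{claim}

\begin{proof}[Proof of Claim \ref{c:form}]
Write $\varphi_1=\sum a_nt^n$. If its slope on $I$ is nonzero, take $\omega=\omega_1$, $\tau=t$, $\kappa=1$, and $c_n=a_n$. Then $a=a_0$, and $v(a_0)>N_{\varphi_1}(x)\ge N_f(x)$.

Suppose instead that the slope is zero. Put $y=\sum_{n\ne0}a_nt^n/(na_0)$. By \eqref{e:gap} and \eqref{e:vn}, each term of $y$ has valuation at least $|n|-v(n)\ge1>e/(p-1)$ on $A_{I_1}$. So $\exp(y)$ converges and $v(\exp(y)-1)>0$ there. Hence $\tau=t\exp(y)$ is a coordinate on $A_{I_1}$ with $v(\tau)=v(t)$, and the functions $N_\varphi$ are the same in both coordinates. By construction, $\omega_1=a_0\,d\tau/\tau$.

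Write $h=\omega_2/\omega_1=\sum h_n\tau^n$, and take $\omega=\omega_2-h_0\omega_1$. Then $\omega=df$, where $f$ has the stated form with $\kappa=2$ and $c_n=a_0nh_n$. As $\omega$ is exact on $A_{I_1}$, Proposition \ref{p:integral} gives the formula for $\lambda_\omega$ with $a=0$. Finally,
\[ \sum c_n\tau^n=a_0\,\tau\frac{dh}{d\tau}=\frac{a_0^2\,\chi}{\varphi_1} \]
is a unit with the same slope as $\chi$.
\end{proof}

\begin{claim}\label{c:breaks}
The function $f$ has at most $2\ell$ breaks in $I_2$.
\end{claim}

\begin{proof}[Proof of Claim \ref{c:breaks}]
Let $n\ne m$ be dominant for $f$ at a point of $I_2$. Comparing its term with the $m$th term, and using \eqref{e:gap} for $\sum c_n\tau^n$ with $\rho=1$, we find $|n-m|\le2v(n)$. Write $v(n)=ej$. Then $p^j\le|n|\le4B+2ej$, so by \eqref{e:pj} either $j\le1$ or $p^j\le8B$. In both cases $\lceil|n-m|/(2e)\rceil\le j\le8B$.

Lemma \ref{l:tower}, with $y_0=m$ and $\xi=0$, now shows that at most $\ell$ such exponents exceed $m$. After a change of sign, it shows that at most $\ell$ are less than $m$. So the concave function $N_f$ has at most $2\ell+1$ slopes on $I_2$.
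\end{proof}

It remains to count the occupied points $x\in I_2$ that are not breaks of $f$. At a point of $Z$ with $v(\tau)=x$, the sum $f(\tau)+a\Log\tau$ has valuation exactly $N_f(x)$, and $\lambda_\omega$ vanishes. Hence
\begin{equation}\label{e:match}
N_f(x)=v(bx+c).
\end{equation}
The function $N_f$ is concave and its slopes are nonzero integers. By cutting at its maximum and using Claim \ref{c:windows}, we cover the occupied points of $I_2$ by at most ten intervals of length at most $225B$, on each of which $N_f$ is strictly monotone.

Consider one of these intervals. Replacing $x$ by $-x$ if necessary, we may suppose that $N_f$ increases on it. Let $y_0<\dots<y_s$ be the integer solutions of \eqref{e:match} there, and suppose $s\ge1$. Then $b\ne0$, and with $\xi=-c/b$ we have
\[ v(y_i-\xi)-v(y_0-\xi)\ge y_i-y_0. \]
It follows that $v(y_0-\xi)=v(y_1-y_0)\ge0$, and so $v(y_i-\xi)\ge y_i-y_0$. Lemma \ref{l:tower} gives $s\le\ell$. Together with Claim \ref{c:breaks}, this shows that $I_2$ has at most $10(\ell+1)+2\ell$ occupied points, as required.
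\end{proof}

\subsection{The count}

\begin{theorem}\label{t:main}
Let $k/\Q_p$ be a finite extension with $e<p-1$ and residue field $\F_q$. Let $X/k$ be a curve of genus $g$, let $P_0\in X(k)$, and let $\Gamma\subseteq J(k)$ have rank $r\le g-3$. Then
\[ \#\{P\in X(k):[P-P_0]\in\Gamma\}\le2000\,(q+1)(g-1)\log^*(r+2). \]
\end{theorem}

\begin{proof}
Since $225(2r+5)\le2^{2^{2^{r+2}}}$, we have $\ell\le5+\log^*(r+2)$. As $\log^*(r+2)\ge1$, this gives $12\ell+14\le86\log^*(r+2)$. There are at most $23(g-1)$ plain intervals and at most $20(g-1)$ deleted points.

We count each deleted point with the plain interval to its right. This adds one to the bound of Proposition \ref{p:plain}, except that we can recover it at the other end, as follows. Suppose the left endpoint $x_0$ of a plain interval $I$ is an integer. The leftmost of the intervals in Claim \ref{c:windows} and the set $I\setminus I_2$ then overlap, but it is simpler to keep the extra point and to use the exact number of points on a component. A chain carrying a smooth $\F_q$-point is stable under Frobenius. If Frobenius preserves its orientation, then the two nodes on each component are rational, so each component has $q-1$ smooth $\F_q$-points. If Frobenius reverses it, then only its middle component has smooth $\F_q$-points, and it has $q+1$ of them.

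To avoid any loss for large $q$, we also note that an occupied deleted point is an integer. Shrinking by $2$ in Proposition \ref{p:plain} was used only through the inequality \eqref{e:gap} and the formula of Claim \ref{c:form}. Both remain valid at the two endpoints of $I_2$: these lie in $I_1$, and the weak form of \eqref{e:gap} extends to them by continuity. So Claim \ref{c:breaks} and the count following it apply on the closure of $I_2$, since they bound the number of all dominant exponents there. Consequently the bound $12\ell+10$ holds for the closure of $I_2$. If $I=(x_0,x_1)$, the remaining points of $[x_0,x_1]$ lie in $[x_0,x_0+2)\cup(x_1-2,x_1]$, which contains at most four integers. If $I_2$ is empty, then $[x_0,x_1]$ contains at most five integers. Thus the closure of a plain interval also has at most $12\ell+14$ occupied points.

These closures cover the chains. So at most
\[ 23\cdot86\,(g-1)\log^*(r+2)=1978\,(g-1)\log^*(r+2) \]
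components of chains are occupied, and each has at most $q+1$ smooth $\F_q$-points. By Proposition \ref{p:chains} and $g\ge3$, at most $7(q+1)(g-1)$ smooth $\F_q$-points lie on no chain. Every point of $Z$ reduces to one of the smooth points just counted. Finally $\mu(2g-2)\le2(q+1)(g-1)$, and the theorem follows from Lemma \ref{l:disks}.
\end{proof}

Theorem \ref{t:mainintro} follows by choosing $k$ as in Remark \ref{r:fields}.

\begin{remark}
The factor $\log^*(r+2)$ enters only through Lemma \ref{l:tower}. In Claim \ref{c:breaks} it accounts for slopes $m$ that lie close to several integers highly divisible by $p$. Integration can then create breaks that the differential does not have. Our argument does not exclude that many such breaks are occupied, and for this reason the bound $O_d(g)$ of Problem \ref{p:main}(2) is not proved here uniformly in $r$.
\end{remark}

\end{document}
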